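\documentclass[12pt]{amsart}

\usepackage{fullpage,url,amssymb,enumerate}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\nr}{{\operatorname{nr}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Selmer group Chabauty and $x^5+y^5=z^p$ for regular primes}
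\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove an analogue of Kummer's theorem for the generalized Fermat equation
  $x^5+y^5=z^p$: it has only trivial coprime solutions when $p$ is a regular prime
  that avoids one or two congruences of Wieferich type. The theorem extends
  to irregular primes for which certain cup products of cyclotomic units do not vanish.
  The equation had been solved for $p \le 19$, and for $p \le 53$ under GRH.
  We solve it unconditionally for all $p \le 101$ and for all regular primes
  $p \not\equiv 1 \bmod 5$ below $9.7 \cdot 10^{14}$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Suppose that we are given a prime~$p$ and want to show that
\begin{equation} \label{E:main}
  x^5 + y^5 = z^p
\end{equation}
has no \emph{nontrivial solution}, by which we mean a solution in coprime nonzero integers.
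For $p \le 3$ this is due to Poonen~\cite{Poonen}, and $p = 5$ is a classical case of
Fermat's Last Theorem. For larger~$p$, the most successful approach so far has three steps.

\begin{enumerate}[1.]\addtolength{\itemsep}{4pt}
  \item Reduce to finding the rational points on $C'_p \colon 5y^2 = 4x^p+1$. \\[0.5ex]
        This was done by Dahmen and Siksek~\cite{DS}, who went on to solve~\eqref{E:main}
        for $p = 7, 19$ and, under the Generalized Riemann Hypothesis, for $p = 11, 13$.
  \item Compute the $2$-Selmer group of the Jacobian of~$C'_p$. \\[0.5ex]
        This needs the class group and the units of~$\Q(2^{1/p})$.
  \item Compare the Selmer group with the $2$-adic points of~$C'_p$. \\[0.5ex]
        This is Stoll's `Selmer group Chabauty'. With it, he solved~\eqref{E:main}
        for $7 \le p \le 19$ and, under GRH, for $23 \le p \le 53$~\cite[Section~8]{Stoll}.
\end{enumerate}

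The range is limited by Step~2, a separate computation in a field of degree~$p$ for each
exponent. To our knowledge no further prime exponent has been settled since;
compare \cite{RG} and~\cite[Section~4.1]{Pinter}. The modular method gives results for all~$p$,
but it is obstructed by the trivial solutions. Billerey, Chen, Dieulefait and Freitas
showed that $z$ must be prime to~$10p$~\cite{BCDF1}, and they reduced the problem
for large~$p$ to an open conjecture of Darmon on images of Galois representations~\cite{BCDF2}.

Here we carry out Selmer group Chabauty for all~$p$ at once, using the prime~$p$ in place of~$2$
and a different curve. The only class group that enters is that of the $p$th cyclotomic field.

Recall that $(p,r)$ is an \emph{irregular pair} if $r$ is even, $2 \le r \le p-3$ and $p$ divides the
Bernoulli number~$B_r$, and that $p$ is \emph{regular} if there is no such pair.
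To an irregular pair, McCallum and Sharifi~\cite{MS} attach cup products~$e_{i,r}$ of cyclotomic
units; see Section~\ref{S:inj}. A \emph{Wall--Sun--Sun prime} is a prime~$p$ whose square
divides the Fibonacci number~$F_{p - (5/p)}$; no example is known. We write $\zeta = e^{2\pi i/5}$.

\begin{theorem} \label{T:main}
  Let $p \ge 13$ be a prime, and assume that
  \begin{enumerate}[\upshape(1)]\addtolength{\itemsep}{3pt}
    \item \label{h1}
          $p$ is regular or, more generally, Vandiver's conjecture holds for~$p$
          and $e_{3,r} \neq 0$ for every irregular pair~$(p,r)$;
    \item \label{h2}
          $p$ is not a Wall--Sun--Sun prime;
    \item \label{h3}
          $p \not\equiv 1 \bmod 5$, or
          $(2+\zeta)^{p-1} \not\equiv (2+\zeta^{-1})^{p-1} \bmod p^2 \Z[\zeta]$.
  \end{enumerate}
  Then $x^5+y^5=z^p$ has no nontrivial solution.
\end{theorem}

\begin{corollary} \label{C:main}
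  The equation $x^5+y^5=z^p$ has no nontrivial solution when
  \begin{enumerate}[\upshape(a)]
    \item $p$ is any prime $\le 101$, or
    \item $p$ is a regular prime with $p \not\equiv 1 \bmod 5$ and $p < 9.7 \cdot 10^{14}$.
  \end{enumerate}
\end{corollary}

GRH is not used. The regular primes below~$2^{31}$ have been determined~\cite{HHO},
so (b) gives tens of millions of explicit exponents. The analogue of the first
case of Fermat's Last Theorem needs no regularity assumption.

\begin{theorem} \label{T:first}
  Let $p \ge 13$ be a prime satisfying condition~\eqref{h3}, for example any prime $p \ge 13$ with
  $p \not\equiv 1 \bmod 5$. Then every nontrivial solution of~\eqref{E:main} has $p^2 \mid xy$.
\end{theorem}

We do not solve~\eqref{E:main} for all~$p$. The usual heuristics suggest that the
hypotheses of Theorem~\ref{T:main} hold for a set of primes of density~$1$, but, as with Kummer's theorem,
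we cannot prove that they hold for infinitely many. We also do not determine~$C'_p(\Q)$.

The main new idea is to use the symmetry $(x,y,z) \mapsto (x, \zeta y, z)$ of~\eqref{E:main},
which is lost on passing to~$C'_p(\Q)$. It turns a solution with $p \mid y$ into a $\Q(\zeta)$-point
on the \emph{untwisted} curve $C \colon y^2 = 4x^p+1$. The trace of this point is a rational point
on the Jacobian of~$C$. Its $p$-adic logarithm has a known direction modulo~$p$,
and descent excludes this direction.

The criterion that excludes it is proved in Section~\ref{S:key}. It goes back to McCallum's
proof of the second case of Fermat's Last Theorem for regular primes~\cite{McCallum}, and we arrange
it along the lines of \cite{PS} and~\cite[Theorem~2.1]{Stoll}. In Section~\ref{S:inj} we
derive its hypothesis from condition~\eqref{h1}, and in Section~\ref{S:second} we
apply it to solutions with $p \mid xy$. Section~\ref{S:first} proves Theorem~\ref{T:first}
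by combining the results of~\cite{BCDF2} with complex multiplication and a reciprocity law.
Corollary~\ref{C:main} is deduced in Section~\ref{S:ex}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The criterion} \label{S:key}

From now on $p = 2g+1 \ge 13$ is a prime, $\xi$ is a primitive $p$th root of unity and $K = \Q(\xi)$.
We write $\F_p(i)$ for the Galois module~$\mu_p^{\otimes i}$. Let $J$ be the Jacobian of the curve
\[ C \colon y^2 = 4x^p + 1 \]
of genus~$g$. This curve is isomorphic to $y^2+y = x^p$, so $J$ has good reduction outside~$p$.

The automorphism $(x,y) \mapsto (\xi x, y)$ defines an action of~$\Z[\xi]$ on~$J$, for which
the $p$-adic Tate module is free of rank one over~$\Z_p[\xi]$. Put $\pi = \xi-1$, so that
$J[p] = J[\pi^{p-1}]$. The group~$J[\pi]$ is generated by the rational point
$T = [(0,1)-\infty]$ of order~$p$. Multiplication by~$\pi^{i-1}$ then shows that
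\begin{equation} \label{E:graded}
  J[\pi^i]/J[\pi^{i-1}] \cong \F_p(1-i) \qquad (i \ge 1).
\end{equation}
By work of Greenberg~\cite{Greenberg}, Gross--Rohrlich and Kurihara (see~\cite[Section~1]{Tzermias}),
\begin{equation} \label{E:tors}
  J(K)[p^\infty] = J[\pi^3] .
\end{equation}

Let $W$ be the ring of integers of the maximal unramified extension~$\Q_p^\nr$ of~$\Q_p$.
Integrating the differentials $\omega_i = x^{i-1}\,dx/y$, for $1 \le i \le g$, gives the abelian logarithm
\[ \log = (\log_1, \ldots, \log_g) \colon J(\Qbar_p) \longrightarrow \Qbar_p^{\,g} , \]
a Galois equivariant homomorphism whose kernel is the torsion subgroup. We define a linear form
\[ \lambda(v_1, \ldots, v_g) = \sum_{i=1}^g i\, 4^i \binom{g}{i} v_i . \]

\begin{theorem} \label{T:key}
  Assume that the natural map
  \[ \sigma \colon J(\Q)/pJ(\Q) \longrightarrow J(\Q_p^\nr)/pJ(\Q_p^\nr) \]
  is injective. Let $R \in J(\Q)$ satisfy $\log R = p^m v$ with $m \ge 0$ and $v \in \Z_p^g$.
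  Then $\lambda(v) \equiv 0 \bmod p$.
\end{theorem}

We need two local lemmas. Let $U$ be the set of points $(x,y)$ on~$C$ with $x \in W$ and
$y \in W^\times$, and let $G \subseteq J(\Q_p^\nr)$ be the subgroup generated by the
classes $[P-\infty]$ with $P \in U$. The use of the automorphism~$\xi$ to evaluate the integrals
in the first lemma follows McCallum.

\begin{lemma} \label{L:log}
  For $P = (x,y) \in U$ we have $\log_i [P-\infty] \equiv x^i/(iy) \bmod pW$.
  Moreover, $\log G = W^g$.
\end{lemma}

\begin{proof}
  The equation of~$C$, with $y$ inverted, defines a smooth affine curve over~$\Z_p$,
  on which $x$ is an \'etale coordinate. The derivation $\partial = x\,d/dx$ satisfies
  $\partial(y^{-1}) = \frac{p}{2}(y^{-3}-y^{-1})$, so it maps $\Z_p[y^{-1}]$
  into~$p\Z_p[y^{-1}]$. Hence the series
  \[ f_i = x^i \sum_{n \ge 0} \frac{(-\partial)^n(y^{-1})}{i^{n+1}} \]
  converges in the $p$-adic completion of the coordinate ring of this curve.
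  We have $f_i \equiv x^i/(iy) \bmod p$ and $\partial f_i = x^i/y$, that is, $df_i = \omega_i$.
  So $f_i$ computes the integral of~$\omega_i$ between two points in the same residue disk.
  This applies to $P$ and~$\xi P$. Since $\xi^* \omega_i = \xi^i \omega_i$ and $\xi$ fixes~$\infty$, we get
  \[ (\xi^i-1) \log_i [P-\infty] = \log_i [\xi P - P] = f_i(\xi P) - f_i(P) = (\xi^i-1) f_i(P) . \]
  Thus $\log_i [P-\infty] = f_i(P)$. This proves the first claim and shows that $\log G \subseteq W^g$.

  Now consider the map $U^g \to W^g$ that sends $(P_1, \ldots, P_g)$ to $\bigl(\sum_j f_i(P_j)\bigr)_i$.
  Writing $P_j = (x_j,y_j)$, its Jacobian determinant is $\det(x_j^{i-1}/y_j)$, which is a unit
  when the~$x_j$ are distinct mod~$p$. On that locus the reduction of the map is \'etale,
  so its image is a nonempty Zariski open subset $V$ of~$\Fbar_p^{\,g}$. By Hensel's Lemma,
  $\log G$ contains every vector in~$W^g$ whose reduction lies in~$V$.
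  Any two translates of~$V$ meet, so every vector in~$W^g$ is a difference of two such vectors.
\end{proof}

\begin{lemma} \label{L:AS}
  If $R \in G \cap J(\Q_p)$, then $\lambda(\log R) \equiv 0 \bmod p$.
\end{lemma}

\begin{proof}
  The reduction of~$C$ is the cuspidal curve $y^2 = (4x+1)^p$, which we parameterize by
  $4x+1 = \tau^2$, $y = \tau^p$. Each $P = (x,y) \in U$ gives a value $\tau(P) \in \Fbar_p^\times$.
  By Lemma~\ref{L:log},
  \begin{equation} \label{E:AS}
    \lambda(\log[P-\infty]) \equiv \frac{(1+4x)^g-1}{y} \equiv \tau(P)^{-1} - \tau(P)^{-p} \bmod p .
  \end{equation}

  We claim that $[P-\infty] \mapsto \tau(P)^{-1}$ extends to a homomorphism $\theta \colon G \to \Fbar_p$.
  The hyperelliptic involution changes the signs of both $[P-\infty]$ and~$\tau(P)$.
  So it is enough to show that $\sum_j \tau(P_j)^{-1} = 0$ whenever $P_1, \ldots, P_n \in U$ and
  $P_1 + \dots + P_n - n\infty$ is the divisor of a function~$h$.
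  After scaling, $h = h_0(x) + h_1(x) y$ with $h_0, h_1 \in W[x]$ not both divisible by~$p$.
  The reduction of~$h$ is then a nonzero polynomial~$\bar{h}(\tau)$ without linear term.
  The norm of~$h$ to~$W[x]$ is a constant times $\prod_j (x-x(P_j))$, and it reduces
  to $\bar{h}(\tau)\bar{h}(-\tau) \neq 0$. So the constant is a unit and $\bar{h}(0) \neq 0$.
  On the smooth locus $y \neq 0$, the divisor of~$\bar{h}$ is the reduction of the divisor of~$h$.
  The roots of~$\bar{h}$, with multiplicity, are therefore the~$\tau(P_j)$, and
  $\sum_j \tau(P_j)^{-1} = -\bar{h}'(0)/\bar{h}(0) = 0$. This proves the claim.

  By~\eqref{E:AS}, $\lambda(\log R) \equiv \theta(R) - \theta(R)^p$ for all $R \in G$.
  Applying the Frobenius automorphism of~$\Q_p^\nr$ to~$R$ replaces $\theta(R)$ by~$\theta(R)^p$.
  So $\theta(R) = \theta(R)^p$ when $R$ is defined over~$\Q_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:key}]
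  Inertia at~$p$ acts nontrivially on $\F_p(1-i)$ for $2 \le i \le p-1$, so
  $J(\Q_p^\nr)[p] = \langle T \rangle$ by~\eqref{E:graded}. By~\eqref{E:tors}, $T \notin pJ(\Q)$.
  Since $\sigma$ is injective, $T \notin pJ(\Q_p^\nr)$, and hence $J(\Q_p^\nr)[p^\infty] = \langle T \rangle$.

  We use induction on~$m$. By Lemma~\ref{L:log} there is $D \in G$ with $\log D = v$,
  and then $R - p^m D$ is a torsion point in~$J(\Q_p^\nr)$. We may multiply $R$, $D$ and~$v$
  by an integer prime to~$p$, and we may add a multiple of~$T$ to~$R$. So we can assume that $R = p^m D$.
  If $m = 0$, then Lemma~\ref{L:AS} gives the result. If $m > 0$, then $R = pR'$ with
  $R' \in J(\Q)$, because $\sigma$ is injective. Since $\log R' = p^{m-1} v$, the inductive hypothesis applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Verifying the injectivity condition} \label{S:inj}

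Let $\calG$ be the Galois group of the maximal extension of~$\Q$ unramified outside $p$ and~$\infty$,
and let $I$ be the inertia group of~$\Q_p$. For a finite $\F_p[\calG]$-module~$M$, we set
\[ H^1_\nr(M) = \ker\bigl(H^1(\calG,M) \to H^1(I,M)\bigr), \qquad
   \Sha^j(M) = \ker\bigl(H^j(\calG,M) \to H^j(\Q_p,M)\bigr).
\]
If $M^I = 0$, then $H^1_\nr(M) = \Sha^1(M)$ by the inflation-restriction sequence.

We recall some standard facts; see \cite{Washington} and~\cite[Sections 2 and~5]{MS}.
Let $\Cl^{(i)}$ be the eigenspace of $\Cl(K) \otimes \F_p$ on which $\Gal(K/\Q)$ acts as it does on~$\F_p(i)$.
By class field theory, $H^1_\nr(\F_p(i))$ is dual to~$\Cl^{(i)}$, and
$H^2(\calG,\F_p(i)) \cong \Cl^{(1-i)}$.

Assume that Vandiver's conjecture holds for~$p$, which means that $\Cl^{(i)} = 0$ for even~$i$.
Then for $1 \le r \le p-1$, the space~$\Cl^{(1-r)}$ has dimension~$1$ if $(p,r)$ is an irregular pair,
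and it is zero otherwise. For odd~$i$, Kummer theory identifies $H^1(\calG,\F_p(i))$ with
the eigenspace of type~$\F_p(1-i)$ in $\Z[\xi,1/p]^\times \otimes \F_p$.
This is a line, spanned by the projection~$\eta_i$ of~$1-\xi$. For an irregular pair~$(p,r)$, one defines
\[ e_{i,r} = \eta_i \cup \eta_{r-i} \in H^2(\calG,\F_p(r)) \cong \F_p . \]

For regular~$p$, the next result is the classical $\pi$-descent. For irregular~$p$ we go three steps
further along the $\pi$-adic filtration. Higher descents of this kind were used for regular primes
by McCallum and Tzermias~\cite{MT}.

\begin{proposition} \label{P:inj}
  If $p$ satisfies condition~\eqref{h1} of Theorem~\ref{T:main}, then $\sigma$ is injective.
\end{proposition}

\begin{proof}
  Since $J$ has good reduction outside~$p$, the Kummer map embeds $\ker\sigma$ into $H^1_\nr(J[p])$.
  Suppose that this group is nonzero, and let $r \le p-1$ be minimal with $H^1_\nr(J[\pi^r]) \neq 0$.
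  The sequence
  \[ H^1_\nr(J[\pi^{r-1}]) \longrightarrow H^1_\nr(J[\pi^r]) \longrightarrow H^1_\nr(\F_p(1-r)) \]
  coming from~\eqref{E:graded} is exact. This is clear for $r = 1$. For $r \ge 2$ we have
  $\F_p(1-r)^I = 0$, so $H^1(I,J[\pi^{r-1}])$ injects into $H^1(I,J[\pi^r])$, which gives exactness.
  By the choice of~$r$, the second map is nonzero. So $(p,r)$ is an irregular pair.
  This finishes the proof for regular~$p$. In general it shows that $12 \le r \le p-3$.

  Let $N = J[\pi^r]/J[\pi^{r-4}]$. Over~$K$, multiplication by~$\pi^{r-4}$ identifies $N$ with~$J[\pi^4]$.
  By~\eqref{E:tors}, the absolute Galois group of~$K$ acts trivially on~$\pi N$ but not on~$N$,
  and it acts on~$N$ through multiplication by elements of $1 + \pi^3\Z[\xi]$. In particular,
  \[ \pi N = \F_p(2-r) \oplus \F_p(3-r) \oplus \F_p(4-r) \]
  as a $\calG$-module, where the last summand is~$\pi^3 N$. The quotient~$M$ of~$N$ by the first two
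  summands is therefore a \emph{nonsplit} extension
  \[ 0 \longrightarrow \F_p(4-r) \longrightarrow M \longrightarrow \F_p(1-r) \longrightarrow 0 . \]
  We have $M^I = 0$, and the map $J[\pi^r] \to \F_p(1-r)$ factors through~$M$. It follows that
  $\Sha^1(M) \to \Sha^1(\F_p(1-r))$ is nonzero. Put $M^* = \Hom(M,\mu_p)$.
  By Poitou--Tate duality~\cite[Theorem~8.6.7]{NSW}, the dual map
  \begin{equation} \label{E:dual}
    \Sha^2(\F_p(r)) \longrightarrow \Sha^2(M^*)
  \end{equation}
  is nonzero as well.

  On the other hand, the class of the nonsplit extension
  \[ 0 \longrightarrow \F_p(r) \longrightarrow M^* \longrightarrow \F_p(r-3) \longrightarrow 0 \]
  in $H^1(\calG,\F_p(3))$ is a nonzero multiple of~$\eta_3$. So the connecting map sends
  $\eta_{r-3}$ to a nonzero multiple of~$e_{3,r}$, which by assumption spans $H^2(\calG,\F_p(r))$.
  Hence $H^2(\calG,\F_p(r)) \to H^2(\calG,M^*)$ is zero. Then so is~\eqref{E:dual}, a contradiction.
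\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An application to the second case} \label{S:second}

In this section and the next, $(a,b,c)$ is a nontrivial solution of~\eqref{E:main},
so $a^5+b^5=c^p$. We will use the following result.

\begin{proposition}[{\cite[Theorems 3 and~4]{BCDF1}}] \label{P:coprime}
  The integer $c$ is prime to~$10p$.
\end{proposition}

Let $L = \Q(\zeta)$ and $\phi = (1+\sqrt{5})/2$. The ring $\Z[\zeta]$ is a principal ideal domain
with units $\pm\zeta^i\phi^j$. Since $5 \nmid c$, the five factors $a+\zeta^d b$ of~$c^p$ are pairwise coprime.
The roots of unity in~$L$ are $p$th powers, so
\begin{equation} \label{E:factor}
  a+b = c_0^p, \qquad a+\zeta b = \phi^j \alpha^p
\end{equation}
with $c_0 \in \Z$, $\alpha \in \Z[\zeta]$ and $0 \le j < p$.
For $u \in L^\times$ prime to~$p$, we define the Fermat quotient
\[ \ell(u) = \frac{u^{p^4-1}-1}{p} \in \Z[\zeta]/p\Z[\zeta] . \]
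The map $\ell$ is a Galois equivariant homomorphism, and $\ell(1+pt) = -t$ for $p$-integral~$t$.
When $p \equiv 1 \bmod 5$, we have $\ell(u) = (u^{p-1}-1)/p$.
For $n = p-(5/p)$ we have $p \mid F_n$ and $\phi^{2n} = 1 + \sqrt{5}\,\phi^n F_n$.
So $\ell(\phi) = 0$ if and only if $p$ is a Wall--Sun--Sun prime.

\begin{lemma} \label{L:unit}
  If $p \mid b$, then $p^2 \mid b$. If in addition $p$ is not a Wall--Sun--Sun prime, then $j = 0$.
\end{lemma}

\begin{proof}
  Put $s = b/a$. By~\eqref{E:factor}, $(1+\zeta s)/(1+s) = \phi^j (\alpha/c_0)^p$. Applying~$\ell$ gives
  \[ (1-\zeta)\,\frac{s}{p} \equiv j\,\ell(\phi) \bmod p . \]
  The right hand side is fixed by complex conjugation, and $\zeta-\zeta^{-1}$ is invertible mod~$p$.
  So $s/p \equiv 0 \bmod p$, and then $j\,\ell(\phi) = 0$.
\end{proof}

\begin{proposition} \label{P:second}
  If $\sigma$ is injective and $p$ is not a Wall--Sun--Sun prime, then $p \nmid ab$.
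\end{proposition}

\begin{proof}
  Suppose otherwise; by symmetry we can assume that $p \mid b$. Since $b \neq 0$, Lemma~\ref{L:unit}
  lets us write $s = b/a = p^{m+1} u$ with $m \ge 1$ and $u \in \Z_p^\times$. It also gives $a+\zeta b = \alpha^p$.
  Substituting $(X,Y) = (a,\zeta b)$ in the identity
  \[ 5(X^2+Y^2)^2 = 4\,\frac{X^5+Y^5}{X+Y} + (X+Y)^4 , \]
  we see that
  \[ P = \Bigl(\frac{c}{\alpha^5},\ \sqrt{5}\,\frac{a^2+\zeta^2b^2}{(a+\zeta b)^2}\Bigr) \in C(L) . \]
  For $1 \le d \le 4$, let $P_d = (x_d,y_d)$ be the conjugate of~$P$ under $\zeta \mapsto \zeta^d$. Then
  \[ R = [P_1+P_2+P_3+P_4-4\infty] \in J(\Q) . \]

  We fix an embedding $L \subset \Q_p^\nr$ and compute~$\log R$. We have
  \[ x_d^p = \frac{1+s^5}{(1+\zeta^d s)^5} \equiv 1 - 5\zeta^d p^{m+1} u \bmod p^{m+2} . \]
  In particular $x_d \equiv 1 \bmod p$. Raising to the $p$th power maps $1+p^kW$ isomorphically
  onto $1+p^{k+1}W$ for each $k \ge 1$. With $\chi$ the quadratic character mod~$5$, we obtain
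  \[ x_d \equiv 1 - 5\zeta^d p^m u \bmod p^{m+1}, \qquad y_d \equiv \chi(d)\sqrt{5} \bmod p . \]
  So $P_d$ lies in the residue disk of the point $Q_d = (1,\chi(d)\sqrt{5}) \in U$.
  The four points~$Q_d$ make up two fibers of~$x$, so $Q_1+Q_2+Q_3+Q_4-4\infty$ is principal.
  On the residue disk of~$Q_d$, the primitive~$f_i$ of~$\omega_i$ from the proof of Lemma~\ref{L:log}
  is a power series in $x-1$ with coefficients in~$W$. Using $\sum_d \chi(d)\zeta^d = \sqrt{5}$, we find that
  \[ \log_i R = \sum_{d=1}^4 \int_{Q_d}^{P_d} \omega_i
              \equiv \sum_{d=1}^4 \frac{x_d-1}{\chi(d)\sqrt{5}}
              \equiv -5p^m u \bmod p^{m+1}
  \]
  for every~$i$. Hence $\log R = p^m v$ with $v \in \Z_p^g$ and $v \equiv -5u\,(1,\ldots,1) \bmod p$. But
  \[ \lambda(1,\ldots,1) = \sum_{i=1}^g i\,4^i\binom{g}{i} = 4g \cdot 5^{g-1} \not\equiv 0 \bmod p , \]
  which contradicts Theorem~\ref{T:key}.
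\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The first case} \label{S:first}

It remains to show that $p \mid ab$. Let $A$ be the Jacobian of Kraus's Frey curve
\begin{equation} \label{E:Frey}
  Y^2 = X^5 + 5ab\,X^3 + 5a^2b^2 X + b^5 - a^5 ,
\end{equation}
and let $A_0$ be the Jacobian of $Y^2 = X^5+1$, which belongs to the trivial solution $(0,1,1)$.
Both have real multiplication by~$\Z[\phi]$ over~$\Q(\sqrt{5})$. We use the following unconditional result.

\begin{theorem}[{Billerey, Chen, Dieulefait and Freitas, \cite[Section~1.5]{BCDF2}}] \label{T:BCDF}
  For every prime $\fp$ of~$\Z[\phi]$ above~$p$, the representation of
  $\Gal(\Qbar/\Q(\sqrt{5}))$ on~$A[\fp]$ is isomorphic to the twist of~$A_0[\fp]$ by
  a character of order dividing~$2$.
\end{theorem}

We regard $A[\fp]$ and~$A_0[\fp]$ as two-dimensional vector spaces over~$\Z[\phi]/\fp$.
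As in the case of Frey elliptic curves (compare~\cite{DM}), such an isomorphism restricts the primes
of multiplicative reduction.

\begin{lemma} \label{L:toric}
  Let $\fq$ be a prime of~$L$ dividing~$c$, and let $\fp \mid p$. Up to a common sign,
  the eigenvalues of the Frobenius at~$\fq$ on~$A_0[\fp]$ are $1$ and~$N\fq$.
\end{lemma}

\begin{proof}
  By Proposition~\ref{P:coprime}, $\fq \nmid 10p$. We have $b \equiv -\zeta^{2d} a \bmod \fq$ for some~$d$.
  With $\rho = \zeta^d a$, the curve~\eqref{E:Frey} reduces to
  \[ Y^2 = (X-2\rho)(X^2+\rho X-\rho^2)^2 , \]
  a rational curve with two nodes. So $A$ has purely toric reduction at~$\fq$.
  The character group of the torus has rank one over~$\Z[\phi]$, and Frobenius acts on it
  $\Z[\phi]$-linearly and with finite order, hence by a sign~$\varepsilon$.
  The semisimplification of~$A[\fp]$ as a module over the decomposition group is therefore unramified,
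  with Frobenius eigenvalues $\varepsilon$ and~$\varepsilon N\fq$. Now apply Theorem~\ref{T:BCDF}.
\end{proof}

\begin{proposition} \label{P:inert}
  If $p \not\equiv 1 \bmod 5$, then $p \mid ab$.
\end{proposition}

\begin{proof}
  Over~$L$, the surface $A_0$ has complex multiplication by~$\Z[\zeta]$. For a prime $\fq \nmid 10$ of~$L$,
  let $\psi(\fq) \in \Z[\zeta]$ be its Frobenius endomorphism. Let $\gamma \in \Gal(L/\Q)$ send $\zeta$ to~$\zeta^2$.
  All CM types of~$L$ are translates of $\{1,\gamma\}$. So by the Shimura--Taniyama formula,
  a conjugate of~$\psi(\fq)$ generates $\fq \cdot \gamma(\fq)$, and $|\psi(\fq)|^2 = N\fq$.
  If $\beta$ generates~$\fq$, then the quotient of this conjugate by $\beta\,\gamma(\beta)$ is a unit
  of absolute value~$1$, hence a root of unity.

  Since $p \not\equiv 1 \bmod 5$, each $\fp \mid p$ is inert in~$L$. So $A_0[\fp]$ is a line over the
  field $\Z[\zeta]/\fp\Z[\zeta]$, on which Frobenius acts as multiplication by~$\psi(\fq)$.
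  For $\fq \mid c$, Lemma~\ref{L:toric} gives $\psi(\fq) \equiv \pm 1 \bmod \fp$ for each~$\fp$,
  and so $\psi(\fq)^2 \equiv 1 \bmod p$. By multiplicativity, it follows that
  \begin{equation} \label{E:CM}
    \text{$\bigl(\beta\,\gamma(\beta)\bigr)^2$ is congruent mod~$p$ to a power of~$\zeta$
          whenever $\beta \in \Z[\zeta]$ divides~$c^p$.}
  \end{equation}

  Let $\beta = a+\zeta b$. We apply~\eqref{E:CM} to $\beta$ and to~$\gamma(\beta)$ and take the quotient.
  Since $\gamma^2$ is complex conjugation, $(\beta/\bar{\beta})^2$ is a power of~$\zeta$ mod~$p$.
  So $\zeta^k\beta^2 \equiv \zeta^{-k}\bar{\beta}^2$ for some $0 \le k \le 4$.
  With $s_k = \zeta^k-\zeta^{-k}$, this reads
  \[ a^2 s_k + 2ab\,s_{k+1} + b^2 s_{k+2} \equiv 0 \bmod p . \]
  Here $s_0 = 0$, $s_3 = -s_2$ and $s_4 = -s_1$, while $s_1$ and~$s_2$ are linearly independent over~$\F_p$
  in $\Z[\zeta]/p\Z[\zeta]$. For $k = 0,1,2,3$, the coefficient of one of $s_1$, $s_2$ is
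  $b^2$, $a^2$, $-b^2$, $-a^2$, respectively, and so $p \mid ab$.

  For $k = 4$ we get $a^2 \equiv b^2$, hence $a \equiv b \bmod p$, since $p \nmid c$.
  Then $\beta\,\gamma(\beta) \equiv -\zeta^4 a^2$. The only power of~$\zeta$ that is congruent to a rational
  integer mod~$p$ is~$1$. So~\eqref{E:CM}, applied to $\beta$ and to~$a+b$, gives $a^4 \equiv 1$
  and $16a^4 \equiv 1 \bmod p$. This is impossible, since $p \nmid 15$.
\end{proof}

For $p \equiv 1 \bmod 5$ we use the prime~$11$ instead of the primes dividing~$c$.

\begin{lemma} \label{L:11}
  If $p \equiv 1 \bmod 5$, then $11 \mid ab$.
\end{lemma}

\begin{proof}
  Fix a prime of~$L$ above~$11$; its residue field is~$\F_{11}$. Let $t, t' \in \F_p$ be the traces of
  its Frobenius on $A_0[\fp]$ and~$A_0[\fp']$, where $\fp$ and~$\fp'$ are the two primes above~$p$.
  The characteristic polynomial of Frobenius for $Y^2 = X^5+1$ over~$\F_{11}$ is
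  \[ \bigl(Z^2-(2+2\sqrt{5})Z+11\bigr)\bigl(Z^2-(2-2\sqrt{5})Z+11\bigr) ; \]
  its roots are the conjugates of the Jacobi sum $1-2\zeta^3+2\zeta^4$.
  So $t^2-t'^2 = \pm 16\sqrt{5} \neq 0$ in~$\F_p$.

  If $11 \mid c$, then $t^2 = t'^2 = 12^2$ by Lemma~\ref{L:toric}, a contradiction.
  Suppose that $11 \nmid abc$. Then $a^5 \equiv b^5 \equiv \pm 1 \bmod 11$, so the right hand side
  of~\eqref{E:Frey} reduces to an odd squarefree polynomial. As $-1$ is not a square mod~$11$,
  the reduced curve has exactly $12$ points over~$\F_{11}$. So Frobenius has trace zero
  on $A[p] = A[\fp] \oplus A[\fp']$. Theorem~\ref{T:BCDF} now gives $t = \pm t'$, again a contradiction.
\end{proof}

The next argument is modeled on Furtw\"angler's use of reciprocity in the first case
of Fermat's Last Theorem; see~\cite[Lecture~IX]{Ribenboim}.

\begin{proposition} \label{P:split}
  If $p \equiv 1 \bmod 5$ and $\ell(2+\zeta) \neq \ell(2+\zeta^{-1})$, then $p \mid ab$.
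\end{proposition}

\begin{proof}
  By Lemma~\ref{L:11} and symmetry, we can assume that $11 \mid b$. Suppose that $p \nmid b$.
  Put $w = \zeta\bar{\alpha}/\alpha \in L$. Since $\zeta^p = \zeta$, \eqref{E:factor} gives
  \[ w^p = \frac{\zeta a+b}{a+\zeta b}, \qquad
     \prod_{i=0}^{p-1} (1+\xi^i w) = 1+w^p = \frac{(1+\zeta)(a+b)}{a+\zeta b} .
  \]
  So $1+w^p$ is a unit times a $p$th power. As $p \nmid c$, both $w$ and~$1+w$ are prime to~$p$. Consider
  \[ \beta = \frac{1+\xi w}{1+w} \cdot \frac{1+\zeta}{1+\xi\zeta} \in L(\xi)^\times , \]
  where the second factor is a unit. Let $\varpi$ be any conjugate of $2+\zeta$; its norm to~$\Q$ is~$11$.
  We compute the $p$th power Hilbert symbols $(\beta,\varpi)_v$ at the finite places~$v$ of the totally
  complex field~$L(\xi)$.

  First let $v \nmid 11p$. If $v(w) \neq 0$, then $v(\beta) = 0$. If $v(w) = 0$, then at most one of
  the factors $1+\xi^i w$ has nonzero valuation, so all their valuations are divisible by~$p$.
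  In both cases $p \mid v(\beta)$. Since $\varpi$ is a unit at~$v$, the symbol is trivial.

  Next let $v \mid 11$. We have $w^p \equiv \zeta^p \bmod 11$, and the $p$th power map is bijective
  on the residue fields~$\F_{11}$ of~$L$. So $w \equiv \zeta$ and $\beta \equiv 1 \bmod 11$.
  Hence $\beta$ is a local $p$th power, and the symbol is trivial.

  There remain the four places above~$p$. They correspond to the embeddings $L \to \Q_p$ and have
  completion~$\Q_p(\xi)$. Put $\nu = (1-\zeta)/(1+\zeta)$. Since $w \equiv w^p \bmod p$, we have
  \[ \beta \equiv 1 + \pi\Bigl(\frac{w^p}{1+w^p} - \frac{\zeta}{1+\zeta}\Bigr)
           = 1 + \pi\,\frac{b}{a+b}\,\nu \bmod \pi^2 .
  \]
  So at each of these places $\beta \equiv \xi^n \bmod \pi^2$, where $n$ is the image of $\nu b/(a+b)$ in~$\F_p$.
  In $\Q_p(\xi)$, units that are $1 \bmod \pi^2$ pair trivially with units that are $1 \bmod \pi^{p-1}$,
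  and hence with all of~$\Z_p^\times$. Moreover, $(\xi,u) = \xi^{(u^{p-1}-1)/p}$ for $u \in \Z_p^\times$,
  with a suitable sign convention for the symbol. The product formula now gives
  \[ \frac{b}{a+b}\,\Tr_{L/\Q}\bigl(\nu\,\ell(\varpi)\bigr) \equiv 0 \bmod p . \]

  This holds for every conjugate~$\varpi$ of~$2+\zeta$, and $p \nmid b$. So $\ell(2+\zeta)$ is orthogonal to all conjugates
  of~$\nu$ under the trace form on $\Z[\zeta]/p\Z[\zeta]$, which is nondegenerate.
  The conjugates $\nu$ and $(1-\zeta^2)/(1+\zeta^2) = (2+\sqrt{5})\nu$ span the $(-1)$-eigenspace of complex conjugation.
  So $\ell(2+\zeta)$ is fixed by complex conjugation, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:first} and~\ref{T:main}]
  Under condition~\eqref{h3}, Propositions \ref{P:inert} and~\ref{P:split} show that $p \mid ab$,
  and then $p^2 \mid ab$ by Lemma~\ref{L:unit}. This is Theorem~\ref{T:first}.
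  Under conditions \eqref{h1} and~\eqref{h2}, Propositions \ref{P:inj} and~\ref{P:second}
  show that $p \nmid ab$. So there is no nontrivial solution when all three conditions hold.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Concrete exponents} \label{S:ex}

\begin{proof}[Proof of Corollary~\ref{C:main}]
  The primes $p \le 11$ are covered by the unconditional results quoted in the introduction.
  Dorais and Klyve~\cite{DK} showed that there is no Wall--Sun--Sun prime below $9.7 \cdot 10^{14}$.
  So (b) follows from Theorem~\ref{T:main}, and for~(a) we only have to check
  conditions \eqref{h1} and~\eqref{h3} for $13 \le p \le 101$.

  Vandiver's conjecture holds for $p < 2^{31}$~\cite{HHO}. For every irregular pair with $p < 10000$,
  the vector $(e_{i,r})_i$ lies on an explicit line, cut out by Steinberg relations and
  antisymmetry~\cite[Theorem~5.1]{MS}. For $p < 1000$ this vector is nonzero, since
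  the cup product pairing on $p$-units is surjective~\cite[Theorem~1.2]{Sharifi}.
  There are four irregular pairs with $p \le 101$. In the tables accompanying~\cite{MS},
  the corresponding lines are spanned by vectors whose coordinates for $i = 1, 3$ are as follows.
  \[ \begin{array}{c|cccc}
       (p,r)   & (37,32) & (59,44) & (67,58) & (101,68) \\ \hline
       i = 1,3 & 1,\ 26  & 1,\ 45  & 1,\ 45  & 1,\ 56
     \end{array}
  \]
  So $e_{3,r} \neq 0$ in each case, and \eqref{h1} holds.

  For~\eqref{h3}, it suffices to give, for each $p \equiv 1 \bmod 5$ in our range, an element~$\zeta_0$
  of order~$5$ in $(\Z/p^2\Z)^\times$ such that the Fermat quotient $(u^{p-1}-1)/p \bmod p$ takes different
  values at $u = 2+\zeta_0$ and at $u = 2+\zeta_0^{-1}$. The following table lists such elements and the two quotients.
  \[ \begin{array}{c|ccccc}
       p                  & 31  & 41 & 61   & 71   & 101  \\ \hline
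       \zeta_0            & 374 & 51 & 3120 & 4072 & 4943 \\
       u = 2+\zeta_0      & 9   & 2  & 13   & 15   & 70   \\
       u = 2+\zeta_0^{-1} & 29  & 13 & 29   & 40   & 37
     \end{array}
  \]
  This completes the proof.
\end{proof}

\begin{remark}
  The bound $101$ is only the point up to which we have checked the hypotheses.
  By the results just quoted, condition~\eqref{h1} for an irregular prime $p < 1000$
  can be decided by linear algebra over~$\F_p$. Conditions \eqref{h2} and~\eqref{h3} each require
  one exponentiation modulo~$p^2$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
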